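\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\one}{\mathbf 1}
\newcommand{\Perm}{\underline{\mathrm{Perm}}}
\newcommand{\Kar}{\mathrm{Kar}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
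\newcommand{\fF}{\mathfrak F}

\begin{document}
\title{Abelian versions of oligomorphic permutation categories with free amalgamation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic $0$ the permutation category $\Perm(G,\mu_t)$ embeds fully faithfully into a pre-Tannakian category whenever $G$ is the oligomorphic group of a free amalgamation class and $\mu_t$ is a twin measure. This covers the Rado graph, the random hypergraphs, Henson's continuum of homogeneous digraphs, and every measure on the Henson graphs. In none of these examples is the measure quasi-regular. For the proof we enlarge $\Perm(G,\mu_t)$ to a category of diagrams in which every diagram factors canonically, by means of the Dulmage--Mendelsohn decomposition of a bipartite graph. As a corollary we obtain large families of tensor ideals of abelian type. In the opposite direction, we show that no such embedding exists for the Levi general linear, symplectic, orthogonal and unitary groups over a finite field at $t=0$.
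\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Abelian versions}
Let $\kk$ be an algebraically closed field of characteristic $0$. New pre-Tannakian categories are usually built in two steps. One first writes down a rigid symmetric monoidal (SM) category $\mathcal E$ by combinatorial means, and then looks for an abelian category containing it. By an \emph{abelian version} of $\mathcal E$ we mean a fully faithful SM functor from $\mathcal E$ to a pre-Tannakian category. The model case is Deligne's category $\underline{\mathrm{Rep}}(S_t)$ at $t\in\mathbb Z_{\geq0}$ \cite{Del,CO}.

This is closely related to the study of tensor ideals. An ideal is \emph{of abelian type} if it is the kernel of an SM functor to a pre-Tannakian category. An abelian version shows that the zero ideal is of abelian type. It also shows that this can be achieved without creating new morphisms.

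\subsection{Oligomorphic permutation categories}
Harman and Snowden \cite{HS1} attach a rigid SM category $\Perm(G,\mu)$ to an oligomorphic group $G$ with a measure $\mu$. Its tensor ideals were classified by Entova-Aizenbud and Heidersdorf \cite{EAH}, who also determined the ideals of abelian type for the classical groups at $t=0$.

If $\mu$ is quasi-regular and nilpotent endomorphisms have trace zero, then $\Perm(G,\mu)$ has an abelian version \cite{HS1,HS3}. What happens without quasi-regularity is one of the main open problems of the theory; see \cite[\S1]{HS2}, \cite[\S1.1]{CS} and \cite[\S1.3]{Sn}. Coulembier and Snowden solved it for the second Delannoy category \cite{CS}, and Flake and Gruber for many of Knop's categories \cite{FG}. To our knowledge, no abelian version was known for the Rado graph or for any Henson graph.

\subsection{Free amalgamation classes}
Free amalgamation is the most basic way of producing oligomorphic groups. Graphs, $K_n$-free graphs, hypergraphs, and digraphs omitting any given set of tournaments all form free amalgamation classes. Burnham-Schmidt and Nekrasov \cite[Theorem 1.6]{BN} showed that every such class carries a family of \emph{twin measures} $\mu_t$, $t\in\kk$, recalled in \S\ref{ss:twin}. As soon as some relation involves two distinct points, these measures are not quasi-regular.

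\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $\fF$ be a free amalgamation class with finitely many structures on each finite set, and let $G$ be the automorphism group of its Fra\"iss\'e limit. Then $\Perm(G,\mu_t)$ has an abelian version for every $t\in\kk$.
\end{introtheorem}

The language and the set of forbidden substructures may both be infinite. For the Henson graphs the twin measures are the only measures \cite{BN}, so the problem is completely solved for these groups.

\begin{introcorollary}[Corollary \ref{cor:henson}]
Let $G$ be the automorphism group of the homogeneous universal $K_n$-free graph. Then $\Perm(G,\mu)$ has an abelian version for every $\kk$-valued measure $\mu$.
\end{introcorollary}

\begin{introcorollary}[Corollary \ref{cor:ideals}]
Each free amalgamation subclass of $\fF$ with the same one-point structures defines a tensor ideal of abelian type in $\Perm(G,\mu_t)$. For the generic oriented graph this gives continuum many such ideals.
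\end{introcorollary}

\subsection{The method}
The last step of our proof is a form of monoidal Ringel duality. The idea that a triangular factorization of morphisms produces an abelian category is due to Sam--Snowden \cite{SS} and Brundan--Stroppel \cite{BS}, and its monoidal form to \cite{FG,CS}. We prove the version we need directly.

The new part is a larger category $\cA\supset\Perm(G,\mu_t)$ in which such a factorization exists. A basic morphism is a finite structure whose vertices are divided between the domain and the codomain. To factor it through a small object, one must cover the relations between the two sides by few vertices. This is a vertex cover problem in a bipartite graph, and minimum covers are not unique. The Dulmage--Mendelsohn decomposition isolates the ambiguous part of the graph. We give $\cA$ extra objects, with \emph{sealed legs}, through which that part passes as a whole. The factorization then becomes unique, and free amalgamation guarantees that its two halves can be chosen independently.

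\subsection{Classical groups at $t=0$}
The other natural family of measures that are not quasi-regular consists of those studied in \cite[Part 4]{EAH}. For them the answer is the opposite one, although nilpotent endomorphisms have trace zero.

\begin{introtheorem}[Theorem \ref{thm:classical}]
For $G=\mathrm{GL}^{\mathrm{Levi}}_\infty,\ \mathrm{Sp}_\infty,\ \mathrm O_\infty,\ \mathrm U_\infty$ over a finite field, the category $\Perm(G,\mu_0)$ has no abelian version.
\end{introtheorem}

Work on the local abelian envelopes in the Levi case is announced in \cite{EAH}, and may overlap with this statement.

\subsection{Aftermath}
Our argument uses the semisimplicity of group algebras, and we do not know the answer in positive characteristic. We claim no universal property for the abelian versions, and we do not treat the measures on the Rado graph that are not twin measures. It would also be interesting to adapt the method to partial orders \cite{Sn}.

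\part{Preliminaries}

\section{Categories and matchings}

\subsection{Conventions}
Categories and functors are $\kk$-linear. A \emph{pre-Tannakian} category is an abelian rigid SM category with $\End(\one)=\kk$, finite-dimensional morphism spaces and objects of finite length. We write $\cA^{\Kar}$ for the additive idempotent completion of $\cA$. An \emph{$\cA$-module} is a covariant functor from $\cA$ to vector spaces. It extends to $\cA^{\Kar}$ and can be applied termwise to complexes.

\subsection{Exceptional sequences}
We use the following standard consequence of the gluing of $t$-structures; see \cite[\S1.4]{BBD} and \cite[\S2]{Bez}.

\begin{theorem}\label{thm:tstructure}
Let $\cK$ be a triangulated category in which $\bigoplus_n\Hom(M,N[n])$ is always finite-dimensional. Let $\Delta_i,\nabla_i$ $(i\geq1)$ be objects such that:
\begin{enumerate}
\item the $\Delta_i$ generate $\cK$ as a thick subcategory;
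\item $\Hom(\Delta_i,\nabla_j[n])$ is $\kk$ if $i=j$ and $n=0$, and is zero otherwise;
\item some morphism $\Delta_i\to\nabla_i$ has its cone in the thick subcategory generated by the $\Delta_j$, $j<i$.
\end{enumerate}
Then $\cK$ has a bounded $t$-structure in which $\cK^{\leq0}$ is the extension closure of the $\Delta_i[n]$, $n\geq0$, and $\cK^{\geq0}$ is the extension closure of the $\nabla_i[n]$, $n\leq0$. Every object of the heart has finite length.
\end{theorem}

\subsection{The Dulmage--Mendelsohn decomposition}

\begin{theorem}\label{thm:DM}
The vertex set of a finite bipartite graph has a unique partition $P\sqcup O\sqcup S$ such that:
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item every neighbor of a vertex of $P$ lies in $O$;
\item every non-empty $T\subseteq O$ lying on one side has more than $|T|$ neighbors in $P$;
\item the subgraph induced on $S$ has a perfect matching.
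\end{enumerate}
\end{theorem}

\begin{proof}
Existence is due to \cite{DM}; it is the bipartite case of the Gallai--Edmonds theorem \cite[\S3.2]{LP}. We recall why the partition is unique. By (M2), (M3) and Hall's theorem there is a matching of size $|O|+|S|/2$, and it can be chosen to avoid any given vertex of $P$. The union of $O$ with either side of $S$ is a vertex cover of the same size. So these matchings are maximum, and every maximum matching covers $O\cup S$. Thus $P$ is the set of vertices missed by some maximum matching, and $O$ is the set of its neighbors.
\end{proof}

\section{Free amalgamation classes}

\subsection{Definitions}
Fix a relational language whose arities are positive. A \emph{tuple} of a structure means a member of one of its relations. Two distinct points are \emph{adjacent}, or \emph{neighbors}, if they occur in a common tuple. A structure is \emph{irreducible} if any two of its points are adjacent. A subset is irreducible if the induced substructure is. If $A_1$ and $A_2$ induce the same structure on their intersection, their \emph{free amalgam} is their union, with no additional tuples.

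Throughout, $\fF$ is a class of finite structures that has a non-empty member and is closed under isomorphisms, induced substructures and free amalgams. We assume that the set $\fF(V)$ of members with underlying set $V$ is finite for every finite $V$. We write $\Omega$ for the Fra\"iss\'e limit and $G=\Aut(\Omega)$, an oligomorphic group.

If $a,b\in A$ are not adjacent, then $A$ is the free amalgam of $A\setminus\{a\}$ and $A\setminus\{b\}$. By induction we obtain:
\begin{equation}\label{eq:irr}
\text{a finite structure lies in $\fF$ if all its irreducible substructures do.}
\end{equation}

Let $Q$ be the disjoint union of one copy of each one-point structure in $\fF$. We call its points \emph{constants}.

\subsection{Functions on structures}
A map of structures is an \emph{h-map} if it restricts to an embedding on each irreducible subset. These are the homomorphism-embeddings of \cite{HN}. They are closed under composition, and they preserve tuples and adjacency.

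For $A,A'\in\fF(V)$ write $A\leq A'$ if the identity of $V$ is an h-map $A\to A'$. This is a partial order. Let $R(V)$ be the algebra of functions $\fF(V)\to\kk$, and let $m_A\in R(V)$ be the indicator function of $\{A' : A'\geq A\}$. The $m_A$ form a basis of $R(V)$.

Let $\pi$ be a map from a finite set $V$ to a structure $B$. The structure $\pi^*B$ on $V$ is defined as follows: a relation holds for a sequence if $\pi$ is injective on its set of entries and the relation holds for the image in $B$. By \eqref{eq:irr}, $\pi^*B\in\fF$ if $B\in\fF$ or $B=\Omega$. For $\pi:V\to V'\sqcup Q$ we define
\[
\pi_*:R(V)\to R(V'),\qquad (\pi_*f)(C)=f\bigl(\pi^*(C\sqcup Q)\bigr).
\]
We extend such maps by the identity on $Q$, and then $(\pi'\pi)_*=\pi'_*\pi_*$.

\begin{lemma}\label{lem:push}
Let $A\in\fF(V)$. Then $\pi_*m_A$ is a linear combination of functions $m_C$ such that $\pi:A\to C\sqcup Q$ is an h-map, and every adjacent pair of $C$ is the image of an adjacent pair of $A$.
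\end{lemma}

\begin{proof}
The function $\pi_*m_A$ is the indicator of the set $U$ of those $C$ for which $\pi$ is an h-map. This set is upward closed. It is empty if $\pi$ identifies two adjacent points or sends one of them to $Q$, so assume that neither happens.

Let $E$ be the graph on $V'$ formed by the images of adjacent pairs. Let $\fF_E\subseteq\fF(V')$ consist of the structures whose adjacent pairs all lie in $E$. For $C\in\fF(V')$, let $\rho(C)$ be obtained by deleting every tuple whose entries do not form a clique of $E$. Then $C$ and $\rho(C)$ agree on each clique of $E$, so $\rho(C)\in\fF_E$ by \eqref{eq:irr}. For the same reason, the indicator of $U$ and the functions $m_C$, $C\in\fF_E$, factor through $\rho$. On the poset $\fF_E$, the indicator of the upward closed set $U\cap\fF_E$ is a linear combination of the $m_C$ with $C\in U\cap\fF_E$.
\end{proof}

\subsection{Twin measures}\label{ss:twin}
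Two points of a structure are \emph{twins} if they are not adjacent and their transposition is an automorphism. Fix $t\in\kk$. By \cite[Theorem 1.6]{BN} there is a measure $\mu_t$ on $\fF$ whose value on a one-point extension $B=A\cup\{b\}$ is
\[
\mu_t(A\subset B)=t\cdot 1_{\{b\text{ has no neighbors}\}}-\#\{a\in A : a\text{ is a twin of }b\}.
\]
By \cite[\S6]{HS1} this is a measure on $G$ relative to the pointwise stabilizers $G_A$ of finite sets. The structure $\Omega$ has weak elimination of imaginaries \cite{MT,Con}, so every open subgroup contains some $G_A$ with finite index. Hence $\mu_t$ extends uniquely to a measure on $G$ \cite[\S3.4(d)]{HS1}. Moreover, $\Perm(G,\mu_t)^{\Kar}$ is the Karoubi completion of its full subcategory on the objects $\cC(\Omega^n)$ \cite[\S3]{EAH}. Morphisms between these objects are $G$-invariant functions on powers of $\Omega$, and they are composed by integration.

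For a $G_A$-invariant function $\varphi$ on $\Omega$, the definition of $\mu_t$ gives
\begin{equation}\label{eq:int}
\int_\Omega\varphi\,d\mu_t=\sum_{a\in A}\bigl(\varphi(a)-\varphi(a')\bigr)+t\sum_{q\in Q}\varphi(b_q).
\end{equation}
Here $a'\notin A$ is a twin of $a$ in $A\cup\{a'\}$, and $b_q\notin A$ is a point of type $q$ without neighbors in $A\cup\{b_q\}$.

\begin{remark}
Suppose that $B\in\fF$ is irreducible and has at least two points. For any $A$, a point of $B$ has a neighbor and no twin in $A\sqcup B$. Thus $\mu_t(A\subset A\sqcup B)=0$, and $\mu_t$ is not quasi-regular.
\end{remark}

Let $V$ be a partition of $\{1,\dots,n\}$, regarded as a set of blocks, and let $f\in R(V)$. We define a function $[V,f]$ on $\Omega^n$. Its value at $a$ is $f(\bar a^*\Omega)$ if $a$ factors through a map $\bar a:V\to\Omega$, and is $0$ otherwise.

\begin{lemma}\label{lem:perm}
The maps $f\mapsto[V,f]$ identify $\bigoplus_V R(V)$ with the space of $G$-invariant functions on $\Omega^n$. Under this identification:
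\begin{enumerate}
\item setting two variables equal merges their blocks and applies $\pi_*$ for the quotient map $\pi$;
\item integrating over a variable that is not alone in its block deletes that variable;
\item integrating over a variable that forms a block $b$ replaces $f$ by $t\sum_{q\in Q}(\pi_q)_*f$, where $\pi_q$ sends $b$ to $q$ and fixes the other blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the points of $\Omega^n$ whose pattern of equalities is exactly $V'$. On them $[V,f]$ vanishes unless $V$ refines $V'$. For $V=V'$ we obtain each invariant function exactly once, by homogeneity. The first claim follows by triangularity. Statements (1) and (2) are immediate. In (3), let $A$ be the set of values of the other variables. Replacing the value $a\in A$ of the integration variable by $a'$ does not change $\bar a^*\Omega$. So only the second sum in \eqref{eq:int} survives.
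\end{proof}

\part{The diagram category}

\section{Construction}

\subsection{Objects and diagrams}

\begin{definition}
An \emph{object} is a structure $x\in\fF$, whose points we call \emph{legs}, with the following labels. Each leg is \emph{neutral}, a \emph{source} or a \emph{pointer}. Each source and each pointer is either \emph{open} or \emph{sealed}. We require that there exist a perfect matching between the sealed sources and the sealed pointers in which matched legs are adjacent.

The tensor product is the disjoint union. The dual $x^*$ is obtained by exchanging sources and pointers. The leg of $x^*$ corresponding to a leg $l$ of $x$ is its \emph{partner} $l^*$. We write $\Iso(x,y)$ for the set of label-preserving isomorphisms of structures, and $\Aut(x)=\Iso(x,x)$.
\end{definition}

\begin{definition}
A \emph{wiring} of $x$ consists of a partition of the neutral legs into blocks and a map from the pointers to $V\sqcup Q$. Here $V$, the set of \emph{vertices}, consists of the blocks and the sources. Every leg $l$ then has a \emph{value} $\nu(l)\in V\sqcup Q$. The value of a neutral leg is its block, the value of a source is the source itself, and the value of a pointer is its image.

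A \emph{diagram} on $x$ is a wiring together with a structure $A\in\fF(V)$ such that:
\begin{enumerate}[label=(D\arabic*)]
\item $\nu:x\to A\sqcup Q$ is an h-map;
\item if $s$ is a sealed source, then $s$ is not the value of an open pointer, and every neighbor of $s$ in $A$ is the value of a neighbor of $s$ in $x$.
\end{enumerate}
Let $\widetilde\Gamma(x)$ be the direct sum of the spaces $R(V)$ over all wirings. We identify a diagram with the vector $m_A$ in the summand of its wiring. Let $\Gamma(x)\subseteq\widetilde\Gamma(x)$ be the span of the diagrams; they form a finite basis of it.
\end{definition}

\subsection{Contraction}
Disjoint union gives a product $\widetilde\Gamma(x)\otimes\widetilde\Gamma(y)\to\widetilde\Gamma(x\otimes y)$. It multiplies functions, so it sends $m_A\otimes m_B$ to $m_{A\sqcup B}$ and takes pairs of diagrams to diagrams.

We define the \emph{contraction} $\widetilde\Gamma(x\otimes y^*\otimes y)\to\widetilde\Gamma(x)$ on a wiring and a function $f\in R(V)$. For each neutral leg $l$ of $y$, merge the blocks of $l$ and $l^*$. Call a resulting block \emph{closed} if it contains no leg of $x$. For each source $s$ of $y^*\otimes y$, draw an arrow from $s$ to $\nu(s^*)$. If the arrows contain a directed cycle, the contraction is zero.

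Otherwise, let $\kappa$ be a map from the set of closed blocks to $Q$. Following the arrows, merging blocks and applying $\kappa$ defines a map $\pi_\kappa:V\to V'\sqcup Q$, where $V'$ consists of the non-closed blocks and the sources of $x$. The map $\pi_\kappa\nu$ defines a wiring of $x$. The contraction is
\[
t^{\#\{\text{closed blocks}\}}\sum_\kappa(\pi_\kappa)_*f,
\]
each term being placed in the summand of its wiring. Note that $\pi_\kappa\nu(l)=\pi_\kappa\nu(l^*)$ for every leg $l$ of $y$.

\begin{lemma}
Contraction maps $\Gamma(x\otimes y^*\otimes y)$ to $\Gamma(x)$.
\end{lemma}

\begin{proof}
Take a diagram with structure $A$, put $\pi=\pi_\kappa$, and let $C$ be as in Lemma \ref{lem:push}. Then (D1) holds for $C$ because h-maps compose.

Let $s$ be a sealed source of $x$. The set $\pi^{-1}(s)$ consists of $s$ and the sources of $y^*\otimes y$ from which the arrows lead to $s$. By (D2), an arrow that ends at a sealed source starts at a sealed source. So $\pi^{-1}(s)$ consists of sealed sources, and no open pointer acquires the value $s$.

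Write $N(a)$ for the set of neighbors of $a$ in $A$, and let $s_1\to s_2$ be an arrow in $\pi^{-1}(s)$. By (D2), an element of $N(s_1)$ has the form $\nu(l)$ for a leg $l$ adjacent to $s_1$. Then $l^*$ is adjacent to $s_1^*$, so $\nu(l^*)\in N(s_2)$ by (D1). Hence $\pi(N(s_1))\subseteq\pi(N(s_2))$. By Lemma \ref{lem:push}, every neighbor of $s$ in $C$ therefore lies in $\pi(N(s))$. This proves (D2).
\end{proof}

Contracting $y_1$ and then $y_2$ is the same as contracting $y_1\otimes y_2$. Indeed, the same blocks are merged and the same arrows are followed, each cycle and each closed block appears in one of the two stages, and $(\pi'\pi)_*=\pi'_*\pi_*$. Contraction also commutes with disjoint union and with relabelling of legs. For $u\in\Gamma(x\otimes y^*)$ and $v\in\Gamma(y\otimes z)$ we write $u\star v\in\Gamma(x\otimes z)$ for the contraction of their product.

Let $1_y$ be the diagram on $y\otimes y^*$ that has one vertex for each pair $\{l,l^*\}$, which is the value of both legs, and whose structure is that of $y$. The operation $1_y\star-$ preserves wirings. It multiplies functions by the indicator of the condition that $\nu|_y$ is an h-map. By (D1) it is therefore the identity on $\Gamma(y\otimes z)$.

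We obtain a rigid SM category $\cA$ with
\[
\Hom_\cA(y,x)=\Gamma(x\otimes y^*),
\]
composition $\star$, and $\End(\one)=\kk$. The identity, evaluation and coevaluation of $y$ are all given by $1_y$. Relabelling $1_y$ along an element of $\Iso(y,x)$ gives an invertible morphism $y\to x$, which we call an \emph{isomorphism diagram}.

\begin{proposition}\label{prop:embed}
There is a fully faithful SM functor $\Perm(G,\mu_t)^{\Kar}\to\cA^{\Kar}$.
\end{proposition}

\begin{proof}
Let $X_q$ be the object with a single neutral leg of type $q$, and put $X=\bigoplus_{q\in Q}X_q$. Then $\Gamma(X^{\otimes n})=\bigoplus_VR(V)$, where $V$ runs over the partitions of $\{1,\dots,n\}$. By Lemma \ref{lem:perm} this is the space of invariant functions on $\Omega^n$. Disjoint union corresponds to the external product of functions. Contraction corresponds to setting two variables equal and integrating over them. So $\cC(\Omega^n)\mapsto X^{\otimes n}$ defines the required functor.
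\end{proof}

\section{Factorization of diagrams}

\subsection{Concise diagrams}

\begin{definition}
Let $v$ be a diagram on $y\otimes z$ with structure $A$. Call a vertex \emph{private} (with respect to $y$) if it is not the value of a leg of $y$. We say that $v$ is \emph{concise at $y$} if:
\begin{enumerate}[label=(C\arabic*)]
\item $\nu$ embeds $y$ as an induced substructure of $A$;
\item every block that contains a leg of $y$ also contains a leg of $z$;
\item if $T$ is a non-empty set of open sources of $y$, none of which is the value of an open pointer of $z$, then $T$ has more than $|T|$ private neighbors.
\end{enumerate}
\end{definition}

In particular, (C1) says that the legs of $y$ have distinct values and that none of these values is a constant. The diagram $1_y$ is concise both at $y$ and at $y^*$.

\begin{theorem}\label{thm:factor}
Let $x,z$ be objects.
\begin{enumerate}
\item If $u$ is a diagram on $x\otimes y^*$ concise at $y^*$, and $v$ is a diagram on $y\otimes z$ concise at $y$, then $u\star v$ is a single diagram. Its structure is the free amalgam over $y$ of the structures of $u$ and $v$.
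\item Every diagram on $x\otimes z$ arises in this way from a triple $(y,u,v)$, which is unique up to relabelling along an isomorphism of $y$.
\end{enumerate}
\end{theorem}

We call $y$ the \emph{interface} of the diagram.

\begin{example}
For the Rado graph, the adjacency operator on $\cC(\Omega)$ is the diagram with two adjacent blocks, one on each side. It factors through an open source, and it also factors through an open pointer. These are the two minimum vertex covers of an edge, and duality exchanges them. The interface is neither of the two. It is the self-dual object that consists of a sealed source adjacent to a sealed pointer.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We first fix some terminology for a diagram $d$ on $x\otimes z$. A block is \emph{shared} if it contains legs of both $x$ and $z$. Every other vertex is a block or a source of just one of the two objects, which we call its \emph{origin}. A vertex of origin $x$ is \emph{pinned} if it is the value of an open pointer of $z$, and symmetrically. The \emph{crossing graph} $H(d)$ is the bipartite graph whose two sides are the unpinned vertices of origin $x$ and of origin $z$, with the adjacency of $d$.

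\smallskip
\emph{Step 1: gluing.} Let $u,v$ be as in (1), with structures $A_1,A_2$. By (C1), the value of a pointer of $y^*$ is a source of $x$ or a block of legs of $x$, and similarly for $y$ and $z$. So the arrows have no cycles. By (C1) and (C2), blocks are merged in pairs and none is closed. Thus the new vertex set is the union of $A_1$ and $A_2$ along the two copies of $y$.

Let $A\in\fF$ be the free amalgam. Each irreducible subset of $A$ lies in $A_1$ or in $A_2$, so the product of $m_{A_1}$ and $m_{A_2}$ is $m_A$. This proves (1).

\smallskip
\emph{Step 2: uniqueness.} Let $d=u\star v$, and regard $y$ as a subset of $A$. The neutral legs of $y$ are the shared blocks. Any other leg of $y$ is a source or a pointer according as its origin is $x$ or $z$. A pinned vertex lies in both $A_1$ and $A_2$, so it is a leg of $y$, and this leg is open by (D2).

Let $P=A\setminus y$, let $O$ be the set of unpinned open legs of $y$, and let $S$ be the set of sealed legs of $y$. This is a partition of $H(d)$. Suppose that $p\in P$ has origin $x$. A neighbor of $p$ of origin $z$ is a source of $y^*$ adjacent to $p$ in $A_1$. It is not sealed, by (D2) for $u$. Together with the symmetric statement, this gives (M1). Condition (M2) follows from (C3), and (M3) holds because $y$ is an object.

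By Theorem \ref{thm:DM}, the diagram $d$ therefore determines $y$ with its labels. It also determines $u$ and $v$, which are the restrictions of $d$ to $A_1$ and $A_2$.

\smallskip
\emph{Step 3: sealed legs in an arbitrary diagram.} Now let $d$ be any diagram on $x\otimes z$, with structure $A$. Let $P\sqcup O\sqcup S$ be the partition of $H(d)$ given by Theorem \ref{thm:DM}. Write $P=P_x\sqcup P_z$ according to origin. Let $T$ be the set of sealed sources of $x$ lying in $O$. Let $W$ be the set of sealed pointers of $x$ with value in $P_z$. We claim that $T$ and $W$ are empty.

By (D2), a neighbor of $T$ in $P_z$ is the value of a leg of $x$. This vertex has origin $z$ and is unpinned, so the leg is a sealed pointer. Hence $T$ has at most $|W|$ neighbors in $P_z$. On the other hand, the matching of $x$ assigns to each $l\in W$ a sealed source. This source is adjacent to $\nu(l)$ by (D1) and unpinned by (D2), so it lies in $T$ by (M1). Hence $|W|\leq|T|$. Now (M2) forces $T=\varnothing$, and then $W=\varnothing$. The same holds with $x$ and $z$ exchanged.

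\smallskip
\emph{Step 4: existence.} Let $y$ be the structure induced on $A\setminus P$. Declare the shared blocks neutral, the vertices in $S$ sealed, and the remaining vertices open. Choose sources and pointers by origin, as in Step 2. By (M1),
\begin{equation}\label{eq:sep}
\text{a tuple meeting $P_x$ contains no vertex of $P\cup S$ of origin $z$,}
\end{equation}
and symmetrically. So a tuple that contains vertices of $S$ of both origins lies in $y$. By (M3), $y$ is an object. Also by \eqref{eq:sep}, $A$ is the free amalgam of $A_1=A\setminus P_z$ and $A_2=A\setminus P_x$ over $y$.

All legs of $x$ have their values in $A_1\sqcup Q$: for open pointers because $P_z$ is unpinned, and for sealed pointers by Step 3. We thus obtain a wiring of $x\otimes y^*$ with structure $A_1$. Call it $u$. It satisfies (D1), since $A_1$ is an induced substructure of $A$.

We check (D2). A sealed source of $x$ is neither pinned nor in $O$, so it is not the value of an open pointer of $y^*$; the rest of (D2) is inherited from $d$. A sealed source of $y^*$ is a vertex of $S$ of origin $z$. It is unpinned, and by \eqref{eq:sep} each tuple of $A_1$ containing it lies in $y$. So $u$ is a diagram.

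Conditions (C1) and (C2) hold by construction. Condition (C3) follows from (M2), because each tuple that meets $P_x$ lies in $A_1$. We construct $v$ from $A_2$ in the same way, and $u\star v=d$ by Step 1.
\end{proof}

\subsection{Weights}
Suppose that $y$ has $n(y)$ neutral, $o(y)$ open and $s(y)$ sealed legs, and that $r(y)$ of its subsets are not irreducible. Its \emph{weight} is
\[
w(y)=\bigl(n(y),\ 2o(y)+s(y),\ o(y),\ r(y)\bigr)\in\mathbb Z_{\geq0}^4.
\]
We order weights lexicographically. This is a well-ordering, and $w(y^*)=w(y)$.

\begin{lemma}\label{lem:weight}
Let $v$ be a diagram on $y\otimes z$ that is concise at $y$. Then $w(y)\leq w(z)$, with equality only if $v$ is an isomorphism diagram. For fixed $z$, only finitely many $y$ admit such a diagram, up to isomorphism.
\end{lemma}

\begin{proof}
By (C1) and (C2) we have $n(y)\leq n(z)$. The private vertices and the values of the pointers of $y$ are distinct vertices of origin $z$, so their number is bounded in terms of $z$. This also bounds the number of sealed sources of $y$ and, by (C3), the number of its unpinned open sources. The pinned sources are values of pointers of $z$. The finiteness statement follows.

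Suppose that $n(y)=n(z)$. Then each block consists of one leg of $y$ and one leg of $z$, so all vertices of origin $z$ are sources. Let each open leg of $z$ put a charge $2$ on its value, and each sealed leg a charge $1$. The total charge is $2o(z)+s(z)$, and every source of $z$ is charged. We choose disjoint sets of vertices, called \emph{pieces}:
\begin{enumerate}[label=(\alph*)]
\item a singleton for each pinned source of $y$ and for the value of each open pointer of $y$;
\item a pair for each unpinned open source of $y$, formed with a private neighbor, using (C3) and Hall's theorem;
\item a pair for each sealed source of $y$, formed with the value of its matched pointer.
\end{enumerate}
There are $o(y)+s(y)/2$ pieces. A piece of type (a) is the value of an open leg of $z$, by (D2). Any other piece consists of a source $a$ of $y$ adjacent to a source $b$ of $z$. Either $b$ is open, or $b$ is sealed and then $a$ is the value of a pointer of $z$, by (D2). So each piece has charge at least $2$, and $2o(y)+s(y)\leq2o(z)+s(z)$.

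Suppose that equality holds. Then all the charge lies on the pieces, and each piece has charge exactly $2$. If there were a piece of type (b), then (C3) would give a private vertex outside all pieces, and this vertex would be charged. So there are no such pieces, and there are no private vertices. The pieces of type (a) now show that $o(y)\leq o(z)$.

If equality holds again, then the pieces of type (c) carry only sealed legs of $z$, one on each vertex. So $\nu$ gives a label-preserving bijection $z\to y^*$, and it is an h-map by (D1) and (C1). Hence $r(y)\leq r(z)$. If these numbers agree, the bijection is an isomorphism, since the entries of any tuple form an irreducible set. Then $v$ is an isomorphism diagram.
\end{proof}

\subsection{Compatibility with tensor products}
The next lemma is the reason why the tensor product will be exact.

\begin{lemma}\label{lem:three}
Let $u$ be a diagram on $x\otimes y^*$ concise at $y^*$. Let $v$ be a diagram on $y\otimes z\otimes z'$ that is concise at $y$ and also concise at $z$. Then $u\star v$ is concise at $z$.
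\end{lemma}

\begin{proof}
By Theorem \ref{thm:factor}(1), the structure of $v$ is an induced substructure of that of $u\star v$. This gives (C1). A block of $v$ that contains a leg of $z$ also contains a leg of $z'$ or of $y$. In the second case it acquires a leg of $x$, by (C2) for $u$. This gives (C2).

Let $T$ be a non-empty set of open sources of $z$, none of which is the value of an open pointer of $x\otimes z'$ in $u\star v$. Let $T_2\subseteq T$ consist of those that are values of open pointers of $y$ in $v$, and put $T_1=T\setminus T_2$. If $T_1\neq\varnothing$, then it has more than $|T_1|$ neighbors in $v$ that are not values of legs of $z$.

The set $T_2$ corresponds to a set of open sources of $y^*$ in $u$, none of which is the value of an open pointer of $x$. If $T_2\neq\varnothing$, it therefore has more than $|T_2|$ private neighbors in $u$. These are not vertices of $v$. So the two sets of neighbors are disjoint and contain no value of a leg of $z$. This gives (C3).
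\end{proof}

\part{Abelian versions}

\section{The main theorem}

Let $\cK$ be the bounded homotopy category of $\cA^{\Kar}$. It is a rigid SM triangulated category, and it contains $\cA^{\Kar}$ as a full subcategory.

\begin{theorem}\label{thm:main}
The category $\cK$ has a bounded $t$-structure whose heart $\cT$ contains $\cA^{\Kar}$, is closed under tensor products and duals, and is pre-Tannakian. Consequently there is a fully faithful SM functor
\[
\Perm(G,\mu_t)\longrightarrow\cT.
\]
\end{theorem}

The proof is given in \S\ref{ss:proof}, after some preparation.

\subsection{Standard modules}
For a weight $w$, let $F_{\leq w}(x,z)\subseteq\Gamma(x\otimes z)$ be the span of the diagrams whose interface has weight at most $w$. Define $F_{<w}$ in the same way.

\begin{lemma}\label{lem:filtration}
\mbox{}
\begin{enumerate}
\item $F_{<w(x)}(x,z)$ is the span of the diagrams that are not concise at $x$.
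\item $F_{\leq w}(x,z)$ is the span of all morphisms $z^*\to x$ that factor through an object of weight at most $w$. The same holds with strict inequalities.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Factor a diagram as $d=u\star v$ with interface $y$. By Lemma \ref{lem:weight} we have $w(y)\leq w(x)$. In case of equality $u$ is an isomorphism diagram, so $d$ is concise at $x$. Conversely, if $d$ is concise at $x$, then $d=1_x\star d$ has interface $x$.

(2) One inclusion follows from Theorem \ref{thm:factor}. For the other, we show by induction on $w(y)$ that $u\star v\in F_{\leq w(y)}$ for all diagrams $u$ on $x\otimes y^*$ and $v$ on $y\otimes z$. If $u$ and $v$ are concise at $y^*$ and $y$, then the interface is $y$. Otherwise one of them factors through an object of smaller weight by (1). Then so does $u\star v$, and the induction hypothesis applies.
\end{proof}

In particular, these subspaces are functorial in $x$ and in $z$. We define the \emph{standard module}
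\[
M_y=\Hom_\cA(y,-)/F_{<w(y)}(-,y^*).
\]
The diagrams on $x\otimes y^*$ that are concise at $y^*$ form a basis of $M_y(x)$. By Lemma \ref{lem:weight},
\begin{equation}\label{eq:low}
M_y(x)=0\ \text{ if }w(x)<w(y),\qquad M_y(x)=\kk[\Iso(y,x)]\ \text{ if }w(x)=w(y).
\end{equation}
Call an $\cA$-module \emph{good} if it has a finite filtration whose subquotients are direct summands of finite sums of standard modules.

\begin{proposition}\label{prop:good}
Fix objects $z_1,z_2$ and a subset $J\subseteq\{1,2\}$. Let $N_J(x)$ be the quotient of $\Gamma(x\otimes z_1\otimes z_2)$ by the span of the diagrams that fail to be concise at some $z_j$ with $j\in J$. Then $N_J$ is a good module.
\end{proposition}

\begin{proof}
The span in question is a submodule by Lemma \ref{lem:filtration}. Factor a diagram on $x\otimes(z_1\otimes z_2)$ as $u\star v$, according to Theorem \ref{thm:factor}. If $v$ is not concise at $z_j$, then neither is $u\star v$, since such diagrams span a submodule. If $v$ is concise at $z_j$, then so is $u\star v$, by Lemma \ref{lem:three}.

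Let $B_y$ be the finite set of diagrams on $y\otimes z_1\otimes z_2$ that are concise at $y$ and at each $z_j$, $j\in J$. Filter $N_J$ by the images of the $F_{\leq w}$. Composition defines a map of modules
\begin{equation}\label{eq:gr}
\bigoplus_{w(y)=w}M_y\otimes_{\kk[\Aut(y)]}\kk[B_y]\longrightarrow F_{\leq w}N_J/F_{<w}N_J,
\end{equation}
where $y$ runs over isomorphism classes. The left side has a basis indexed by the $\Aut(y)$-orbits of pairs $(u,v)$. By Theorem \ref{thm:factor} and the previous paragraph, this basis is mapped bijectively to a basis of the right side. So \eqref{eq:gr} is an isomorphism. Only finitely many $B_y$ are non-empty, by Lemma \ref{lem:weight}. Since $\kk[\Aut(y)]$ is semisimple, $N_J$ is good.
\end{proof}

\subsection{Standard complexes}
Write $y'\prec y$ if $w(y')<w(y)$ and there is a diagram on $y'\otimes y^*$ concise at $y'$, or one on $y'^*\otimes y$ concise at $y'^*$. We replace $\prec$ by its transitive closure. It is invariant under duality. By Lemma \ref{lem:weight}, the well-ordering of weights and K\"onig's lemma, only finitely many isomorphism classes lie below any given object.

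By \eqref{eq:gr} with $J=\varnothing$, the kernel of $\Hom(y,-)\to M_y$ has a finite filtration by summands of sums of modules $M_{y'}$ with $y'\prec y$. Minimal projective resolutions exist because $\cA^{\Kar}$ is Krull--Schmidt. By induction, the minimal resolution of $M_y$ is finite, and by the Yoneda lemma it has the form $\Hom(\Delta_y,-)$ for a complex
\[
\Delta_y=(y\to y^1\to\dots\to y^m).
\]
Here $y$ is in degree $0$, and each $y^i$ is a summand of a sum of objects below $y$. Thus for $x\in\cA$,
\begin{equation}\label{eq:delta}
\Hom_\cK(\Delta_y,x)=M_y(x),\qquad\Hom_\cK(\Delta_y,x[n])=0\quad(n\neq0).
\end{equation}
We put $\nabla_y=(\Delta_{y^*})^*=(\dots\to y^{-1}\to y)$.

\begin{lemma}\label{lem:acyclic}
\mbox{}
\begin{enumerate}
\item $\Hom_\cK(\Delta_x,\nabla_y[n])$ is $\kk[\Iso(x,y)]$ for $n=0$, and is zero for $n\neq0$.
\item If $N$ is good, the complex $N(\nabla_y)$ has cohomology only in degree $0$. This cohomology is the quotient of $N(y)$ by the images of all $N(f)$, where $f:y'\to y$ and $w(y')<w(y)$.
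\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:delta}, $\Hom_\cK(\Delta_x,\nabla_y[n])=H^n(M_x(\nabla_y))$. If $w(x)\geq w(y)$, statement (1) follows from \eqref{eq:low}. The duals of \eqref{eq:low} and \eqref{eq:delta} show that $\Hom_\cK(y',\nabla_y[n])=0$ for all $n$ whenever $w(y')<w(y)$. If $w(x)<w(y)$, this applies to every term of $\Delta_x$, which proves (1).

The vanishing in (2) now holds for standard modules, and it passes to summands and extensions. The vanishing of $\Hom_\cK(y',\nabla_y)$ says that every $f:y'\to y$ with $w(y')<w(y)$ factors through $y^{-1}$. This identifies $H^0$.
\end{proof}

\begin{proposition}\label{prop:triple}
For all objects $x,y,z$, the complex $\Gamma(\nabla_x\otimes\nabla_y\otimes\nabla_z)$ has cohomology only in degree $0$.
\end{proposition}

\begin{proof}
This is the total complex of a bounded triple complex. We take cohomology in one variable at a time, using Proposition \ref{prop:good}, Lemma \ref{lem:acyclic}(2) and Lemma \ref{lem:filtration}.

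For objects $b,c$, the module $\Gamma(-\otimes b\otimes c)$ is good. So $\Gamma(\nabla_x\otimes b\otimes c)$ resolves the quotient $N'(b,c)$ of $\Gamma(x\otimes b\otimes c)$ whose basis consists of the diagrams concise at $x$. The module $N'(-,c)$ is good. So $N'(\nabla_y,c)$ resolves the quotient $N''(c)$ whose basis consists of the diagrams concise at $x$ and at $y$. Finally $N''$ is good, so $N''(\nabla_z)$ has cohomology only in degree $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

\begin{proof}
\emph{Step 1: the $t$-structure.} Let $\Lambda$ be the set of pairs $\lambda=(y,e)$, where $y$ runs over the isomorphism classes of objects and $e$ over the conjugacy classes of primitive idempotents of $\kk[\Aut(y)]$. Let $\Delta_\lambda$ be the summand of $\Delta_y$ that resolves $M_ye$. Let $\nabla_\lambda$ be the corresponding summand of $\nabla_y$. Both have the image of $e$ as their term of degree $0$. The complexes $\Delta_y$ and $\nabla_y$ are direct sums of complexes of this form.

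The set $\Lambda$ is countable, and only finitely many elements lie below any given one. So we can list its elements in a sequence compatible with $\prec$. We check the hypotheses of Theorem \ref{thm:tstructure}.

By induction, each $y$ lies in the thick subcategory generated by $\Delta_y$ and the $\Delta_{y'}$ with $y'\prec y$. This gives (1). Condition (2) follows from Lemma \ref{lem:acyclic}(1), because $\kk[\Aut(y)]$ is split semisimple. The identity in degree $0$ defines a morphism $\Delta_\lambda\to\nabla_\lambda$ whose cone is built from objects below $y$, which gives (3). We obtain a bounded $t$-structure whose heart $\cT$ has objects of finite length.

\smallskip
\emph{Step 2: duals.} Duality exchanges the $\Delta$'s and the $\nabla$'s, so it exchanges $\cK^{\leq0}$ and $\cK^{\geq0}$. An object $N$ lies in $\cK^{\geq0}$ if and only if $\Hom(\Delta_z,N[n])=0$ for all $z$ and all $n<0$. By \eqref{eq:delta}, $\cA^{\Kar}\subseteq\cK^{\geq0}$. By duality, $\cA^{\Kar}\subseteq\cT$.

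\smallskip
\emph{Step 3: tensor products.} By rigidity and Proposition \ref{prop:triple},
\[
\Hom_\cK\bigl(\Delta_z,(\nabla_x\otimes\nabla_y)[n]\bigr)=H^n\,\Gamma(\nabla_x\otimes\nabla_y\otimes\nabla_{z^*})=0\qquad(n\neq0).
\]
So $\nabla_x\otimes\nabla_y\in\cK^{\geq0}$. Since $\cK^{\geq0}$ is the extension closure of the $\nabla_\lambda[n]$, $n\leq0$, it is closed under tensor products. By duality the same holds for $\cK^{\leq0}$, and hence for $\cT$.

Thus $\cT$ is an abelian rigid SM category with $\End(\one)=\kk$, finite-dimensional morphism spaces and objects of finite length. The last assertion of the theorem follows from Proposition \ref{prop:embed}.
\end{proof}

\begin{remark}
The subquotients in $\cT$ of objects of $\Perm(G,\mu_t)$ form a pre-Tannakian subcategory. It is an abelian version generated by the \'etale algebra $\cC(\Omega)$, so it is discrete in the sense of \cite{HS2}.
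\end{remark}

\section{Examples and tensor ideals}

\subsection{Graphs and digraphs}
Theorem \ref{thm:main} applies to the Rado graph and to the generic $d$-uniform hypergraph, with or without a forbidden clique. It also applies to the oriented graphs that omit a given set of tournaments. Henson \cite{Hen} showed that there are continuum many distinct classes of this last kind.

\begin{corollary}\label{cor:henson}
Let $n\geq3$, and let $G$ be the automorphism group of the homogeneous universal $K_n$-free graph. Then $\Perm(G,\mu)$ has an abelian version for every $\kk$-valued measure $\mu$.
\end{corollary}

\begin{proof}
By \cite[Corollary 4.5]{BN}, every measure with values in a field on the class of $K_n$-free graphs is one of the $\mu_t$. As recalled in \S\ref{ss:twin}, a measure on $G$ is determined by its restriction to this class. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Tensor ideals of abelian type}

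\begin{corollary}\label{cor:ideals}
Let $\fF'\subseteq\fF$ be a free amalgamation class with the same one-point structures as $\fF$. Then $\Perm(G,\mu_t)$ has a tensor ideal $\mathcal I_{\fF'}$ of abelian type with the following description. Its morphisms $\cC(\Omega^m)\to\cC(\Omega^n)$ are spanned by the indicators of the orbits in $\Omega^{m+n}$ whose underlying structure is not in $\fF'$. Distinct classes give distinct ideals.
\end{corollary}

\begin{proof}
Embed the Fra\"iss\'e limit $\Omega'$ of $\fF'$ into $\Omega$, and put $G'=\Aut(\Omega')$. Restriction of invariant functions sends $[V,f]$ to $[V,f|_{\fF'(V)}]$. By Lemma \ref{lem:perm} it commutes with composition and with tensor products. So it defines an SM functor
\[
\Perm(G,\mu_t)^{\Kar}\to\Perm(G',\mu_t)^{\Kar}
\]
with the stated kernel, and this kernel determines $\fF'$. Compose the functor with the abelian version for $\fF'$.
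\end{proof}

For the Rado graph, the classes of $K_n$-free graphs give a strictly descending chain of ideals of abelian type with zero intersection. For the generic oriented graph, Henson's classes give continuum many ideals of abelian type.

\section{The classical groups at \texorpdfstring{$t=0$}{t=0}}

Let $G$ be one of $\mathrm{GL}^{\mathrm{Levi}}_\infty$, $\mathrm{Sp}_\infty$, $\mathrm O_\infty$, $\mathrm U_\infty$ over a finite field, with the measure $\mu_0$ of \cite{HS3}; see also \cite[Part 4]{EAH}. By \cite{EAH}, the quotient of $\Perm(G,\mu_0)^{\Kar}$ by the negligible ideal is semisimple. In particular, nilpotent endomorphisms have trace zero.

In the Levi case let $\mathbf V,\mathbf V'$ be the two graded components of the defining space. In the other cases let both be the defining space. Then $\mu_0(\mathbf V)=0$. Composing the form with a non-trivial additive character gives a $G$-invariant non-degenerate bicharacter $\chi:\mathbf V'\times\mathbf V\to\kk^\times$.

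\begin{theorem}\label{thm:classical}
The category $\Perm(G,\mu_0)$ has no abelian version.
\end{theorem}

\begin{proof}
Suppose that it is a full SM subcategory of a pre-Tannakian category $\cT$. The object $B=\cC(\mathbf V)$ is a Hopf algebra under the pointwise product, and $\cC(\mathbf V')$ is one under convolution. The kernel $\chi$ defines a morphism of Hopf algebras $\Phi:\cC(\mathbf V')\to B$. Let $H\subseteq B$ be its image in $\cT$.

We have $\int_{\mathbf V}\chi(a,v)\,d\mu_0(v)=0$ for every $a$. For $a=0$ the integral is $\mu_0(\mathbf V)$. For $a\neq0$, translate by a vector $v_0$ with $\chi(a,v_0)\neq1$. Hence the integration map $B\to\one$ vanishes on $H$.

A Hopf algebra in a rigid abelian braided category has an invertible subobject of integrals \cite{BKLT}. So there is a non-zero $I\subseteq H$ on which $H$ acts through its counit. Let $J\subseteq B$ be the ideal generated by $I$. Since $B$ is commutative, $H$ also acts on $J$ through its counit.

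The algebra $B$ is separable, so every $B$-module is a summand of a free one, and the category of $B$-modules is rigid abelian. Hence $J$ is generated by an idempotent $e\in\Hom(\one,B)$ \cite[Remark 1.18]{DMi}. By fullness, $e$ is a non-zero invariant function on $\mathbf V$. It satisfies $\chi(a,v)e(v)=e(v)$ for all $a$ and $v$, so it is the indicator $\delta_0$ of the origin.

Thus $J\cong\one$ is simple, and $I=J$. It follows that $\delta_0:\one\to B$ factors through $H$. This is impossible, because $\delta_0$ has integral $1$.
\end{proof}

\begin{thebibliography}{BKLT}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BKLT]{BKLT} Y. Bespalov, T. Kerler, V. Lyubashenko, V. Turaev, \emph{Integrals for braided Hopf algebras}, J. Pure Appl. Algebra 148 (2000).
\bibitem[Bez]{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003).
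\bibitem[BS]{BS} J. Brundan, C. Stroppel, \emph{Semi-infinite highest weight categories}, Mem. Amer. Math. Soc. 293 (2024).
\bibitem[BN]{BN} A. Burnham-Schmidt, I. Nekrasov, \emph{Measures on classes of graphs I: Henson graphs and their complements}, arXiv:2612.11673.
\bibitem[CO]{CO} J. Comes, V. Ostrik, \emph{On Deligne's category $\underline{\mathrm{Rep}}^{ab}(S_d)$}, Algebra Number Theory 8 (2014).
\bibitem[Con]{Con} G. Conant, \emph{An axiomatic approach to free amalgamation}, J. Symb. Log. 82 (2017).
\bibitem[CS]{CS} K. Coulembier, A. Snowden, \emph{The second Delannoy category}, arXiv:2601.15574.
\bibitem[Del]{Del} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in: Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res. (2007).
\bibitem[DMi]{DMi} P. Deligne, J. Milne, \emph{Tannakian categories}, Lecture Notes in Math. 900 (1982).
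\bibitem[DM]{DM} A. L. Dulmage, N. S. Mendelsohn, \emph{Coverings of bipartite graphs}, Canad. J. Math. 10 (1958).
\bibitem[EAH]{EAH} I. Entova-Aizenbud, T. Heidersdorf, \emph{Tensor ideals of oligomorphic permutation categories}, arXiv:2611.34187.
\bibitem[FG]{FG} J. Flake, J. Gruber, \emph{Monoidal Ringel duality and monoidal highest weight envelopes}, arXiv:2512.19558.
\bibitem[HS1]{HS1} N. Harman, A. Snowden, \emph{Oligomorphic groups and tensor categories}, arXiv:2204.04526.
\bibitem[HS2]{HS2} N. Harman, A. Snowden, \emph{Discrete pre-Tannakian categories}, arXiv:2304.05375.
\bibitem[HS3]{HS3} N. Harman, A. Snowden, \emph{Classical interpolation categories}, arXiv:2507.12216.
\bibitem[Hen]{Hen} C. W. Henson, \emph{Countable homogeneous relational structures and $\aleph_0$-categorical theories}, J. Symb. Log. 37 (1972).
\bibitem[HN]{HN} J. Hubi\v cka, J. Ne\v set\v ril, \emph{All those Ramsey classes (Ramsey classes with closures and forbidden homomorphisms)}, Adv. Math. 356 (2019).
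\bibitem[LP]{LP} L. Lov\'asz, M. D. Plummer, \emph{Matching theory}, North-Holland (1986).
\bibitem[MT]{MT} D. Macpherson, K. Tent, \emph{Simplicity of some automorphism groups}, J. Algebra 342 (2011).
\bibitem[SS]{SS} S. Sam, A. Snowden, \emph{The representation theory of Brauer categories I: triangular categories}, Appl. Categ. Structures 30 (2022).
\bibitem[Sn]{Sn} A. Snowden, \emph{Measures on partial orders}, arXiv:2609.02021.
\end{thebibliography}

\end{document}
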